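\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{theorem-m}{Main Theorem}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cont}{\operatorname{cont}}

\title{Huber's finiteness theorem for arbitrary complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Huber's theorem on complete surfaces to complete Riemannian manifolds of every dimension. The only hypothesis is that the negative part of the sectional curvature is integrable against two-dimensional Hausdorff content, which on a surface is Huber's hypothesis. We show that the manifold then has finite topological type, that its Betti numbers are bounded in terms of the dimension and this integral, and that its volume growth is at most Euclidean. This unifies the finiteness theorems of Huber, Gromov and Abresch, and it gives finite point conformal compactification for manifolds conformally immersed in the sphere. The main tool is a Toponogov theorem with a Gauss--Bonnet error term. We prove it by mapping the manifold, without increasing distances, to a comparison surface obtained from a fixed point argument.
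\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

Building on the work of Cohn-Vossen \cite{CV35}, Huber \cite{Hu57} proved that a complete open surface has finite topological type and is parabolic as soon as the negative part of its Gaussian curvature is integrable. The hypothesis is one-sided and scale invariant, and nothing else is assumed. The purpose of this paper is to prove a theorem with the same features in all dimensions.

Earlier extensions go in two directions. The first is conformal. Chang, Qing and Yang \cite{CQY00}, Carron and Herzlich \cite{CH02}, Chen and Li \cite{CL22}, and Ma and Qing \cite{MQ20} obtained finite point compactifications from integral curvature bounds. In these results the manifold is assumed to be conformally flat or a conformal domain in a closed manifold. The second direction treats general metrics, under pointwise bounds. Gromov \cite{Gr81} bounded the Betti numbers in terms of the diameter and a lower curvature bound. Abresch \cite{Ab85, Ab87} proved finite topological type, with a bound on the Betti numbers, when the sectional curvature is at least $-\lambda(d(o,\cdot))$ for a nonincreasing $\lambda\geq0$ with $\int_0^\infty t\lambda(t)\,dt<\infty$. Kondo and Tanaka \cite{KT10} compared radial curvatures with those of a surface of revolution of finite total curvature (see also \cite{KS19}). These bounds depend only on the distance to one point, and on a surface they do not follow from Huber's hypothesis.

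Let $K^-(x)$ be the negative part of the least sectional curvature at $x$. The obvious scale invariant candidate for a general hypothesis is $K^-\in L^{n/2}$. It is not sufficient when $n\geq3$: using Gallot's necks \cite{Gal88}, Ma and Qing \cite[Section 3.1]{MQ20} produced such a manifold with infinitely many ends. In fact no Lebesgue norm of $K^-$ is sufficient (see the end of Section \ref{Sec:finite}). We keep Huber's integrand, and we keep the measure two-dimensional.

\begin{definition}\label{Def:T}
For a subset $X$ of a complete Riemannian manifold $(M^n,g)$, the total negative curvature of $X$ is
$$
\T(X)=\inf\Big\{\sum_j a_jr_j^2:\ K^-\leq\sum_j a_j1_{B(x_j,r_j)}\text{ on }X\Big\}.
$$
The infimum is over countable families of open balls in $M$ and numbers $a_j\geq0$.
\end{definition}

This is the upper integral of $K^-$ against two-dimensional Hausdorff content. It is scale invariant and does not involve the volume. Our first result says that it controls triangles in the way $\int K^-dA$ does on a surface. We write $|xy|$ for the distance.

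\begin{theorem}\label{Thm:triangle}
Let $(M^n,g)$ be complete, and let distinct points $p,x,y$ be joined by minimizing geodesics. Let $\alpha_p,\alpha_x,\alpha_y$ be the angles of this triangle, and let $\tilde\alpha_p,\tilde\alpha_x,\tilde\alpha_y$ be the angles of the Euclidean triangle with the same side lengths. Then
$$
\sum_{v\in\{p,x,y\}}(\tilde\alpha_v-\alpha_v)_+\leq 5\,\T\big(\bar B(x,|px|)\cup\bar B(y,|py|)\big).
$$
\end{theorem}

For $K^-=0$ this is Toponogov's theorem. The constant does not depend on the dimension or on the shape of the triangle. For comparison geometry under $L^p$ curvature bounds we refer to \cite{PSW97, PW97}. To prove Theorem \ref{Thm:triangle} we construct a nonpositively curved surface $\Sigma$ and a $1$-Lipschitz map $M\to\Sigma$ that is isometric on $\{p,x,y\}$. The curvature of $\Sigma$ at a point is essentially minus the maximum of $K^-$ on the fiber over that point. Each of the two objects depends on the other, so we find them together as a fixed point. The Gauss--Bonnet formula on $\Sigma$ then gives the estimate.

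Theorem \ref{Thm:triangle} is informative only where $\T$ is small. Combining it with an induction on the amount of negative curvature, we obtain the two inputs of Gromov's argument for every finite value of $\T$.

\begin{theorem}\label{Thm:scales}
Let $(M^n,g)$ be complete with $\T(M)<\mu$. There is a constant $N(n,\mu)$ with the following properties.
\begin{enumerate}
\item Every closed ball of radius $R$ is covered by $N(n,\mu)$ sets of diameter at most $R/2$.
\item For every $o\in M$, the critical values of $d(o,\cdot)$ meet at most $N(n,\mu)$ of the intervals $[2^l,2^{l+1})$, $l\in\mathbb{Z}$.
\end{enumerate}
\end{theorem}

The conformal half of Huber's theorem comes from a volume estimate. It may be compared with \cite{Gal88, Car20}.

\begin{theorem}\label{Thm:volume}
If $(M^n,g)$ is complete and $\T(M)<\infty$, then $\Vol B(x,r)\leq Cr^n$ for all $x$ and $r$, with $C$ independent of $x$ and $r$.
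\end{theorem}

Together these give the extension of Huber's theorem.

\begin{theorem-m}
Let $(M^n,g)$, $n\geq2$, be a complete connected Riemannian manifold with $\T(M)<\mu<\infty$.
\begin{enumerate}
\item $M$ is compact or diffeomorphic to the interior of a compact manifold with boundary.
\item Over any field, $\sum_i b_i(M)\leq C(n,\mu)$.
\item If $M$ is noncompact, then it is $n$-parabolic.
\end{enumerate}
\end{theorem-m}

For $n=2$, $\T(M)$ is finite if and only if $\int_MK^-dA$ is finite, and we recover Huber's theorem. The finiteness theorems of Gromov and Abresch are special cases as well, apart from the values of the constants. In general the negative curvature may be unbounded and scattered over infinitely many centers and scales, and the manifold may collapse. Under a lower volume bound the hypothesis follows from an ordinary $L^1$ condition.

\begin{corollary}\label{Cor:L1}
Let $(M^n,g)$ be complete and connected, with $\Vol B(x,1)\geq v>0$ for all $x$. If $I=\int_M\sup_{B(x,3)}K^-\,dvol(x)$ is finite, then $M$ has finite topological type and $\sum_ib_i(M)\leq C(n,I/v)$.
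\end{corollary}

In the setting of \cite{MQ20} we obtain finite point compactifications in every dimension, with no pointwise assumption on the curvature or its derivatives.

\begin{corollary}\label{Cor:conformal}
Let $(M^n,g)$ be complete, connected and noncompact, with $\T(M)<\infty$.
\begin{enumerate}
\item If $M$ is conformally a domain in a closed connected manifold, then its complement is finite.
\item If $n\geq3$, then every conformal immersion $M\to\mathbb{S}^n$ is an embedding that omits only finitely many points.
\end{enumerate}
\end{corollary}

The hypotheses in \cite{MQ20} concern the Ricci curvature and those in \cite{KT10} only radial planes, so we do not claim to subsume these results. In the Main Theorem, Ricci curvature cannot replace sectional curvature, by the examples of Sha and Yang \cite{SY89}.

Section \ref{Sec:preli} collects the background. We prove Theorem \ref{Thm:triangle} in Section \ref{Sec:triangle}. Section \ref{Sec:finite} contains Theorem \ref{Thm:scales}, parts (1) and (2) of the Main Theorem, and examples. In Section \ref{Sec:volume} we prove Theorem \ref{Thm:volume} and finish the proofs of the Main Theorem and its corollaries.

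\section{Preliminaries and background}\label{Sec:preli}

In this section we relate $\T$ to the classical hypotheses and state the results that we quote. Manifolds are smooth, connected and without boundary.

\subsection{Huber's hypothesis and the total negative curvature}\label{Subsec:T}

Let $H^2_\infty(X)$ be the infimum of $\sum r_j^2$ over coverings of $X$ by balls $B(x_j,r_j)$. Covering each set $\{2^l<K^-\leq2^{l+1}\}$ separately, we get
$$
\T(M)\leq4\int_0^\infty H^2_\infty(\{K^->t\})\,dt .
$$
On a surface $H^2_\infty\leq\pi^{-1}\mathrm{Area}$ by Vitali's covering theorem. Hence $\T(M)\leq\frac4\pi\int_MK^-dA$. The converse implication follows from \eqref{Equ:Ln2} below.

If $K^-\leq1$ and $\operatorname{diam}M\leq D$, then a single ball gives $\T(M)\leq D^2$. If $K^-\leq\lambda(d(o,\cdot))$ with $\lambda$ nonincreasing, then the balls $B(o,2^l)$, $l\geq0$, give
$$
\T(M)\leq\lambda(0)+4\sum_{l\geq0}4^l\lambda(2^l),
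$$
which is finite when $\int_0^\infty t\lambda(t)\,dt$ is. Letting the radii become dense in $(0,\infty)$ gives the sharper bound $\T(M)\leq2\int_0^\infty t\lambda(t)\,dt$.

\subsection{Lipschitz maps and Hadamard surfaces}

We need the following form of Kirszbraun's theorem.

\begin{theorem}\label{Thm:LS} (Lang--Schroeder \cite{LS97}, see also \cite[Theorem 5.1]{AKP11})
Let $\kappa\leq0$. Let $X$ be a complete Alexandrov space of curvature at least $\kappa$, and let $Y$ be a complete $CAT(\kappa)$ space. Then every $1$-Lipschitz map from a subset of $X$ to $Y$ has a $1$-Lipschitz extension to $X$.
\end{theorem}

We also use standard properties of a Hadamard surface \cite{BH99}. The distance is convex along pairs of geodesics, and the squared distance to a point is strictly convex. Projection to a closed convex set is $1$-Lipschitz. The angles of a triangle are at most its Euclidean comparison angles.

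Our comparison surfaces are built as follows. Let $k\geq0$ be a smooth bounded function on $\R^2$. In polar coordinates, solve $\phi_{rr}=k\phi$ with $\phi(0,\theta)=0$ and $\phi_r(0,\theta)=1$, and put
$$
\Sigma_k=(\R^2,\ g_k=dr^2+\phi^2d\theta^2).
$$

\begin{lemma}\label{Lem:surface}
$\Sigma_k$ is a smooth Hadamard surface of curvature $-k$, and its metric depends continuously on $k$ in $C^\infty_{loc}$. Let $\Delta\subset\Sigma_k$ be the closed region bounded by a nondegenerate geodesic triangle. Then
\begin{equation}\label{Equ:area}
\mathrm{Area}(\Delta\cap B(w,r))\leq\tfrac{3\pi}2r^2\quad\text{for all }w\in\Delta,\ r>0.
\end{equation}
\end{lemma}

\begin{proof}
For $w\in\R^2$ let $u(t,w)$ solve $u_{tt}=|w|^2k(tw)u$ with $u(0,w)=0$ and $u_t(0,w)=1$. Then $\phi(w)/|w|=u(1,w)=1+|w|^2v(w)$ with $v$ smooth. Hence
$$
g_k=|dw|^2+v\,(2+|w|^2v)\,(w_1dw_2-w_2dw_1)^2
$$
is smooth and depends continuously on $k$. Its curvature is $-\phi_{rr}/\phi=-k$. It is complete because it dominates the Euclidean metric.

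By the Gauss--Bonnet formula, $\omega=\int_\Delta k\,dA<\pi$. Use geodesic polar coordinates $(t,\theta)$ centered at $w\in\Delta$, with area form $j\,dt\,d\theta$. Since $\Delta$ is convex, each ray meets it in an initial segment. On that segment $j_t\leq s(\theta):=1+\int kj\,dt$, where the integral is over the segment. So $j\leq s(\theta)t$, and $\int s\,d\theta=2\pi+\omega<3\pi$. This gives \eqref{Equ:area}.
\end{proof}

\subsection{Critical points of distance functions}

A point $x\neq o$ is critical for $d(o,\cdot)$ if every vector at $x$ makes an angle at most $\pi/2$ with some minimizing geodesic from $x$ to $o$. We recall the isotopy lemma of Grove and Shiohama and Gromov's covering lemma. Both are proved in \cite{Ch91}.

\begin{lemma}\label{Lem:isotopy} (\cite{GS77, Ch91})
If $d(o,\cdot)$ has no critical value in $[r,R]$, then $B(o,r)\to B(o,R)$ is a homotopy equivalence. If it has none in $[r,\infty)$, then $B(o,r)\to M$ is a homotopy equivalence, and $M$ is compact or diffeomorphic to the interior of a compact manifold with boundary.
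\end{lemma}

Fix a field of coefficients. Let $\cont(p,r)$ be the rank of the map $H_*(B(p,r))\to H_*(B(p,5r))$.

\begin{lemma}\label{Lem:covering} (\cite{Gr81}, \cite[Section 5]{Ch91})
Suppose that $B(p,r)\subset M^n$ is covered by $N$ balls of radius $10^{-n-3}r$ centered in $B(p,r)$. Then
$$
\cont(p,r)\leq C(n,N)\sup\{\cont(q,t):\ q\in B(p,r),\ t\leq r/100\}.
$$
\end{lemma}

\section{Triangle comparison through maps to surfaces}\label{Sec:triangle}

In this section we prove Theorem \ref{Thm:triangle}. We first give a criterion for an optimal Lipschitz extension to be $1$-Lipschitz. Then we construct a surface for which the criterion holds.

\subsection{Optimal Lipschitz extensions}

The curvature condition in the next lemma compares each point only with its own image. The proof adapts the study of the maximally stretched set by Thurston \cite{Th86} and by Gu\'eritaud and Kassel \cite[Section 5]{GK17}. For variable curvature see also \cite{DK25}.

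\begin{lemma}\label{Lem:extension}
Let $M$ be complete, and let $A\subset M$ be a nonempty closed set such that $W=M\setminus A$ is bounded. Let $f:A\to\Sigma_k$ be $1$-Lipschitz. Let $F:M\to\Sigma_k$ be an extension of $f$ whose Lipschitz constant $L$ is the least possible. If
\begin{equation}\label{Equ:fiber}
k(F(z))>K^-(z)\quad\text{for all }z\in\bar W,
\end{equation}
then $L\leq1$.
\end{lemma}

\begin{proof}
Suppose that $L>1$, and call an $L$-Lipschitz extension of $f$ optimal. The function $\lip G(z)=\inf_{r>0}\Lip(G|_{B(z,r)})$ is upper semicontinuous, and its supremum is $\Lip G$ because $M$ is a length space. So for optimal $G$ the set $E(G)=\{\lip G=L\}$ is a nonempty compact subset of $\bar W$. Let $E$ be the intersection of all these sets. By the Lindel\"of property, $E=\bigcap_iE(G_i)$ for some sequence of optimal maps $G_i$.

Put $F_0=F$. Let $F_i(z)$ be the point at fraction $t_i>0$ along the geodesic from $F_{i-1}(z)$ to $G_i(z)$. Any two optimal maps are within $2L\sup d(\cdot,A)$ of each other. So if $\sum t_i$ is small, the $F_i$ converge uniformly to an optimal map $F_*$ that still satisfies \eqref{Equ:fiber}. By convexity of the distance, for every ball $B$ and every $i$,
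$$
L-\Lip(F_*|_B)\geq t_i\prod_{j>i}(1-t_j)\,\big(L-\Lip(G_i|_B)\big).
$$
Therefore $E(F_*)=E$, and $E$ is nonempty.

Fix $z\in E$ and let $w=F_*(z)$. Choose $c$ with $k(w)>c>K^-(z)$. For all small $\rho$, the ball $B=\bar B(z,\rho)$ is convex and has curvature at least $-c$, while $B'=\bar B(w,2L\rho)$ has curvature at most $-c$. After its distances are divided by $L$, the space $B'$ is $CAT(-cL^2)$, and in particular $CAT(-c)$. By Theorem \ref{Thm:LS}, both $1$-Lipschitz and $L$-Lipschitz maps from subsets of $B$ to $B'$ extend to $B$ with the same constant.

An $L$-Lipschitz map $B\to B'$ that agrees with $F_*$ on $\partial B\cup(A\cap B)$ can be glued to $F_*$ outside $B$, and the result is optimal. Since $z\in E$, we conclude:
\begin{equation}\label{Equ:noimprove}
\text{every such map has $\lip=L$ at $z$.}
\end{equation}

Let $Y=\{u\in\partial B:\ d(w,F_*u)=L\rho\}$. For $u\in Y$, let $v(u)$ be the direction from $z$ to $u$, and let $e(u)$ be the direction from $w$ to $F_*u$. Let $\ell_\kappa(\theta)$ be the third side of a hinge with sides $\rho,\rho$ and angle $\theta$ in constant curvature $\kappa$. For $u,u'\in Y$, hinge comparison in $B'$ and in $B$ gives
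$$
\ell_{-cL^2}\big(\angle(e(u),e(u'))\big)\leq L^{-1}d(F_*u,F_*u')\leq|uu'|\leq\ell_{-c}\big(\angle(v(u),v(u'))\big).
$$
Since $\ell_{-cL^2}>\ell_{-c}$ on $(0,\pi)$, it follows that
\begin{equation}\label{Equ:angles}
\angle(e(u),e(u'))\leq\angle(v(u),v(u')),\ \text{with equality only at $0$ or $\pi$.}
\end{equation}

\emph{If $z\in A$, then $Y$ is nonempty.} Otherwise extend $f|_{A\cap B}$ to a $1$-Lipschitz map $G:B\to B'$. Consider the map equal to $G$ on $(A\cap B)\cup B(z,\epsilon)$ and to $F_*$ on $\partial B$. It is $L$-Lipschitz for small $\epsilon$, because $\max_{\partial B}d(w,F_*\,\cdot)<L\rho$. Its extension to $B$ contradicts \eqref{Equ:noimprove}.

\emph{If $z\notin A$ and $\rho<d(z,A)$, then there are $u,u'\in Y$ with $v(u')=-v(u)$ and $e(u')=-e(u)$.} Suppose first that $0$ is not in the convex hull of $e(Y)$. Then a small displacement of $w$ gives a point $w'$ with $\max_{\partial B}d(w',F_*\,\cdot)<L\rho$. The map equal to $w'$ near $z$ and to $F_*$ on $\partial B$ is $L$-Lipschitz, which again contradicts \eqref{Equ:noimprove}. So $\sum s_ie(u_i)=0$ for some $u_i\in Y$ and $s_i>0$. By \eqref{Equ:angles},
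$$
0=\Big|\sum s_ie(u_i)\Big|^2\geq\Big|\sum s_iv(u_i)\Big|^2\geq0.
$$
Hence equality holds in \eqref{Equ:angles} for every pair $u_i,u_j$. All these angles are $0$ or $\pi$, and one of them must be $\pi$.

Call a unit speed geodesic segment $\sigma$ in $M$ tight if $F_*\circ\sigma$ is a geodesic of speed $L$. A tight segment is minimizing, since geodesics in $\Sigma_k$ are minimizing. It lies in $E(F_*)=E$. The two statements above show that there is a tight segment of positive length. It is not contained in $A$, because $f$ is $1$-Lipschitz.

Suppose that a tight segment ends at a point $z\notin A$. For small $\rho$, its point $u''$ at distance $\rho$ from $z$ belongs to $Y$. Take $u,u'$ as above. The angles from $v(u'')$ to $v(u)$ and to $v(u')$ add up to $\pi$, and so do the corresponding angles for $e$. So equality holds in \eqref{Equ:angles}, and $u''\in\{u,u'\}$. Thus the segment extends beyond $z$ and remains tight.

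Since $W$ is bounded, we can extend a tight segment in $W$ in both directions until it reaches $A$. Then $f$ multiplies the distance between its endpoints by $L>1$, a contradiction.
\end{proof}

\subsection{Construction of the comparison surface}

\begin{proof}[Proof of Theorem \ref{Thm:triangle}]
If equality holds in a triangle inequality, then the comparison angles are $\pi,0,0$. The angle at the middle vertex is $\pi$, and there is nothing to prove. So assume that all three triangle inequalities are strict. Put
$$
U=B(x,|px|)\cup B(y,|py|),\qquad A=(M\setminus U)\cup\{x,y\}.
$$
Note that $p\in M\setminus U$. Let $\ell=\max\{|px|,|py|\}$, $\kappa=\max_{\bar U}K^-$ and $D=\{w\in\R^2:|w|\leq\ell\}$. The proof has four steps.

\vskip 0.1in
\noindent{\bf Step 1.} We set up a finite dimensional family of extension problems. Fix $\eta\in(0,1)$. Choose smooth functions $\psi_1,\dots,\psi_N\geq0$ on $\R^2$, with supports of diameter at most $\eta^2$, such that $\sum\psi_i\leq1$ everywhere and $\sum\psi_i=1$ on $D$. Pick $w_i\in\operatorname{supp}\psi_i$. For $b$ in the cube $Q=[0,\kappa+2]^N$, put $k_b=\sum b_i\psi_i$, and let $d_b$ be the distance of $\Sigma_{k_b}$. Then $d_b(0,w)=|w|$, and
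\begin{equation}\label{Equ:bilip}
|w-w'|\leq d_b(w,w')\leq C_1|w-w'|\quad\text{on }D,
\end{equation}
where $C_1$ depends only on $\kappa$ and $\ell$.

Let $\bar x=(|px|,0)$. Consider the $d_b$-distance from $\bar x$ to $|py|(\cos\theta,\sin\theta)$ for $\theta\in[0,\pi]$. It is strictly increasing by the first variation formula, because the connecting geodesic crosses the rays from $0$ transversally. It runs from $\big||px|-|py|\big|$ to $|px|+|py|$. So exactly one point $\bar y_b$ of this half circle has $d_b(\bar x,\bar y_b)=|xy|$, and it depends continuously on $b$.

Let $\Delta_b\subset D$ be the triangular region with vertices $0,\bar x,\bar y_b$. Define $f_b:A\to\Delta_b$ by
$$
f_b(x)=\bar x,\qquad f_b(y)=\bar y_b,\qquad f_b=0\text{ on }M\setminus U.
$$
This map is $1$-Lipschitz by the definition of $U$. Using cutoff functions near $x$ and $y$, we see that it has Lipschitz extensions to $M$, with constants bounded independently of $b$. Let $L(b)$ be the least Lipschitz constant of an extension $M\to\Sigma_{k_b}$. It is attained by a map into $\Delta_b$, by projection and the Arzel\`a--Ascoli theorem.

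\vskip 0.1in
\noindent{\bf Step 2.} We select almost optimal extensions continuously in $b$. Let $(z_m)_{m\geq1}$ be dense in $M$. For $\epsilon>0$ consider the functional
$$
\mathcal{E}_{b,\epsilon}(F)=\Lip_b(F)+\epsilon\sum_m2^{-m}|F(z_m)|^2
$$
on extensions of $f_b$, where $\Lip_b$ refers to $d_b$. Projection to $\Delta_b$ increases neither term, so a minimizer with values in $\Delta_b$ exists. Under geodesic interpolation of maps the first term is convex and the second is strictly convex. Hence the minimizer is unique. We call it $F_{b,\epsilon}$. Comparison with an optimal map gives
\begin{equation}\label{Equ:almost}
\Lip_b(F_{b,\epsilon})\leq L(b)+\epsilon\ell^2 .
\end{equation}

Suppose that $b'\to b$. There are diffeomorphisms $\Psi_{b'}$ of $\R^2$ that fix $0$ and $\bar x$, send $\bar y_b$ to $\bar y_{b'}$, and tend to the identity in $C^1$. If $F:M\to\Delta_b$ extends $f_b$, then $\Psi_{b'}\circ F$ extends $f_{b'}$. Since $\Delta_b$ is convex, $\limsup\Lip_{b'}(\Psi_{b'}\circ F)\leq\Lip_b(F)$.

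This has two consequences. First, $L$ is upper semicontinuous on $Q$. Second, every subsequential uniform limit of the equi-Lipschitz maps $F_{b',\epsilon}$ minimizes $\mathcal{E}_{b,\epsilon}$, because Lipschitz constants are lower semicontinuous. By uniqueness, $F_{b,\epsilon}$ is continuous in $b$ for the uniform topology.

\vskip 0.1in
\noindent{\bf Step 3.} We find the fixed point. For a continuous map $F:M\to D$, put
$$
G_F(w)=\max_{z\in\bar U}\big(K^-(z)-\eta^{-1}|w-F(z)|\big)_+ .
$$
This function takes values in $[0,\kappa]$, is $\eta^{-1}$-Lipschitz in $w$, and is continuous in $F$. It satisfies $G_F(F(z))\geq K^-(z)$ for $z\in\bar U$. By Step 2,
$$
b\longmapsto\big(G_{F_{b,\epsilon}}(w_i)+2\eta\big)_{i=1}^N
$$
is a continuous map of $Q$ into itself. By Brouwer's theorem it has a fixed point $b_\epsilon$.

Along a sequence $\epsilon\to0$ we have $b_\epsilon\to b$, and $F_{b_\epsilon,\epsilon}$ converges uniformly to an extension $F:M\to\Delta_b$ of $f_b$. By \eqref{Equ:almost} and the upper semicontinuity of $L$, we get $\Lip_b(F)=L(b)$. Moreover $b_i=G_F(w_i)+2\eta$ for all $i$. The supports of the $\psi_i$ have diameter at most $\eta^2$, so
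\begin{equation}\label{Equ:fixed}
G_F+\eta\leq k_b\leq G_F+3\eta\quad\text{on }D.
\end{equation}
The first inequality gives \eqref{Equ:fiber}. By Lemma \ref{Lem:extension}, $F$ is $1$-Lipschitz.

\vskip 0.1in
\noindent{\bf Step 4.} We apply the Gauss--Bonnet formula. The map $F$ preserves the distances among $p,x,y$. So it maps each side of the given triangle isometrically onto the corresponding side of $\Delta_b$. As $F$ is $1$-Lipschitz, the angles $\bar\alpha_v$ of $\Delta_b$ satisfy $\bar\alpha_v\leq\alpha_v$. They also satisfy $\bar\alpha_v\leq\tilde\alpha_v$. Therefore
\begin{equation}\label{Equ:GB}
\sum_v(\tilde\alpha_v-\alpha_v)_+\leq\sum_v(\tilde\alpha_v-\bar\alpha_v)=\int_{\Delta_b}k_b\,dA .
\end{equation}

Suppose that $K^-\leq\sum_ja_j1_{B(x_j,r_j)}$ on $\bar U$, and let $\tau>0$. By compactness there is $J$, independent of $\eta$, with
$$
K^-<\tau+\sum_{j\leq J}a_j1_{B(x_j,r_j)}\quad\text{on }\bar U.
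$$
If $w\in\Delta_b$ and $G_F(w)>0$, then some $z\in\bar U$ has $G_F(w)\leq K^-(z)$ and $|w-F(z)|\leq\kappa\eta$. If this $z$ lies in $B(x_j,r_j)$, then $d_b(w,F(x_j))<r_j+C_1\kappa\eta$ by \eqref{Equ:bilip}. So \eqref{Equ:fixed} gives
$$
k_b\leq3\eta+\tau+\sum_{j\leq J}a_j1_{B(F(x_j),\,r_j+C_1\kappa\eta)}\quad\text{on }\Delta_b,
$$
with balls taken in $\Sigma_{k_b}$. By \eqref{Equ:area},
$$
\int_{\Delta_b}k_b\,dA\leq\frac{3\pi}2\Big((3\eta+\tau)\ell^2+\sum_{j\leq J}a_j(r_j+C_1\kappa\eta)^2\Big).
$$
The left side of \eqref{Equ:GB} does not depend on $\eta$ or $\tau$. Let $\eta\to0$, then $\tau\to0$, and take the infimum over all families of balls. Since $3\pi/2<5$, the theorem follows.
\end{proof}

\section{Finite topological type and Betti numbers}\label{Sec:finite}

In this section we follow the scheme of Gromov \cite{Gr81}. The new difficulty is that a large amount of negative curvature may be concentrated at any place and any scale. We fix
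$$
\delta=1/500,\qquad\beta=10^{-4}.
$$
Where $\T\leq\delta$, Theorem \ref{Thm:triangle} has error at most $1/100$. We write $D(p,R)$ for the least number of sets of diameter at most $R/2$ that cover $\bar B(p,R)$. We will use the Euclidean inequality
\begin{equation}\label{Equ:euclid}
|xy|\leq\big||px|-|py|\big|+\tilde\alpha_p\min\{|px|,|py|\}.
\end{equation}

\subsection{Balls and annuli with little negative curvature}

\begin{lemma}\label{Lem:ball}
If $\T(\bar B(p,2R))\leq\delta$, then $D(p,R)\leq C(n)$.
\end{lemma}

\begin{proof}
Divide the unit sphere at $p$ into $C(n)$ sets of angular diameter at most $1/100$. Divide $[0,R]$ into four equal intervals. Classify the points of $\bar B(p,R)$ by their distance from $p$ and by the direction of one minimizing geodesic from $p$. Two points in the same class have $\tilde\alpha_p\leq1/50$ by Theorem \ref{Thm:triangle}. By \eqref{Equ:euclid}, their distance is at most $R/2$.
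\end{proof}

In the next lemma nothing is assumed about the curvature in $B(o,\rho/4)$. This is possible because the set on the right of Theorem \ref{Thm:triangle} has $p$ on its boundary.

\begin{lemma}\label{Lem:annulus}
Let $R\geq2\rho>0$, and suppose that $\T(\bar B(o,2R)\setminus B(o,\rho/4))\leq\delta$. Suppose that the sphere $\{|o\,\cdot|=\rho\}$ is partitioned into $N$ cells of diameter at most $\beta\rho$. Let $X=\{x:2\rho\leq|ox|\leq R\}$.
\begin{enumerate}
\item $X$ is covered by $16N$ sets of diameter at most $R/8$.
\item A sequence of critical points $y_i\in X$ of $d(o,\cdot)$ with $|oy_{i+1}|\geq2|oy_i|$ has at most $2^N$ terms.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\neq y$ be points of $X$. Let $\sigma,\gamma$ be unit speed minimizing geodesics from $o$ to $x,y$ such that $\sigma(\rho)$ and $\gamma(\rho)$ lie in the same cell. Put $p=\sigma(\rho)$ and $q=\sigma(\rho/2)$. Then
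$$
|oy|-\rho\leq|py|\leq|oy|-\rho+\beta\rho,\qquad |py|+\tfrac\rho2-\beta\rho\leq|qy|\leq|py|+\tfrac\rho2 .
$$
It follows that the four closed balls $\bar B(p,|qp|)$, $\bar B(y,|qy|)$, $\bar B(x,|px|)$ and $\bar B(y,|py|)$ lie in $\bar B(o,2R)\setminus B(o,\rho/4)$. So Theorem \ref{Thm:triangle} holds with error $1/100$ for the triangles $qpy$ and $pxy$.

Let $\theta$ be the comparison angle of $qpy$ at $p$. The law of cosines gives
$$
1+\cos\theta\leq\beta\rho\big(|qp|^{-1}+|py|^{-1}\big)\leq3\beta,
$$
so $\theta\geq\pi-1/40$. Hence a minimizing geodesic from $p$ to $y$ makes an angle at most $1/40+1/100$ with $\sigma'(\rho)$. In the triangle $pxy$ we therefore have
\begin{equation}\label{Equ:narrow}
\tilde\alpha_p\leq1/20.
\end{equation}

By \eqref{Equ:euclid}, $|xy|\leq\big||ox|-|oy|\big|+\beta\rho+R/20$. To prove (1), classify the points of $X$ by the cell met by one minimizing geodesic from $o$, and by $16$ intervals for the distance from $o$.

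To prove (2), attach to $y_i$ the set of all cells met by minimizing geodesics from $o$ to $y_i$. If there are more than $2^N$ terms, then two of them, $x=y_i$ and $y=y_j$ with $i<j$, have the same set of cells. Fix a minimizing geodesic from $x$ to $y$. Since $x$ is critical, we can choose $\sigma$ so that the angle of $pxy$ at $x$ is at most $\pi/2$. We then choose $\gamma$ through the same cell as $\sigma$. Now $\tilde\alpha_x\leq\pi/2+1/100$, and \eqref{Equ:narrow} gives $\tilde\alpha_y\geq\pi/2-3/50$. But $|py|\geq2|px|$ forces $\tilde\alpha_y\leq\pi/6$, a contradiction.
\end{proof}

We also need an elementary covering fact.

\begin{lemma}\label{Lem:chain}
Let $0<s\leq\rho$. Suppose that $D(q,t)\leq N$ for all $q\in\bar B(o,\rho)$ and $t\leq s$. Then $\bar B(o,\rho)$ is covered by $C(N,\rho/s)$ sets of diameter at most $\beta\rho$.
\end{lemma}

\begin{proof}
Suppose that $\bar B(o,u)$, with $u\leq\rho$, is covered by $P$ of its subsets of diameter at most $s/2$. Then $\bar B(o,u+s/2)$ is covered by $P$ closed balls of radius $s$ centered in $\bar B(o,u)$. Hence it is covered by $PN$ sets of diameter at most $s/2$. Starting from $u=s$, we reach $\bar B(o,\rho)$ in at most $2\rho/s$ steps. Then we apply the hypothesis a bounded number of times to halve the diameters.
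\end{proof}

\subsection{Doubling and critical scales}

\begin{proof}[Proof of Theorem \ref{Thm:scales}]
Fix balls $B_j=B(x_j,r_j)$ with $K^-\leq\sum a_j1_{B_j}$ on $M$, such that the masses $m_j=a_jr_j^2$ have sum at most $\mu$. Put $s_j(q)=|qx_j|+r_j$, so that $B_j\subset B(q,s_j(q))$. Let $h=\delta/2$, and choose $\Lambda\geq2$ with $16\mu\leq h(\Lambda-1)^2$.

If $B_j$ meets $\bar B(q,t)$ and $s_j(q)>\Lambda t$, then $r_j>(\Lambda-1)t/2$. Replacing all such balls by $B(q,2t)$ costs at most $h$ in total. So for every $X\subset\bar B(q,t)$,
\begin{equation}\label{Equ:local}
\T(X)\leq h+\sum\{m_j:\ s_j(q)\leq\Lambda t,\ B_j\cap X\neq\emptyset\}.
\end{equation}

\emph{Proof of (1).} Put $m(q,t)=\sum\{m_j:s_j(q)\leq11\Lambda t\}$. We show by induction on $i\geq1$ that there is $N_i=N_i(n,\mu)$ such that
$$
m(p,R)\leq ih\quad\Longrightarrow\quad D(p,R)\leq N_i .
$$
Taking $i\geq\mu/h$ then proves (1). The case $i=1$ follows from \eqref{Equ:local} and Lemma \ref{Lem:ball}.

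Assume the statement for $i$, and let $m(p,R)\leq(i+1)h$. Define
$$
s=\sup\{t\leq R:\ m(q,t)\leq ih\text{ for all }q\in\bar B(p,4R)\}.
$$
We have $s>0$, because $m(q,t)\leq\sum\{m_j:r_j\leq11\Lambda t\}$, which tends to $0$ with $t$. By induction,
\begin{equation}\label{Equ:small}
D(q,t)\leq N_i\quad\text{for }q\in\bar B(p,4R),\ t\leq s/2 .
\end{equation}
Put $\rho=88\Lambda s$. If $\rho\geq R/8$, then $R/s$ is bounded, and Lemma \ref{Lem:chain} bounds $D(p,R)$.

So assume that $\rho<R/8$. Then $2s<R$, and some $o\in\bar B(p,4R)$ has $m(o,2s)>ih$. The balls counted in $m(o,2s)$ lie in $B(o,\rho/4)$, and they are also counted in $m(p,R)$. The other balls counted in $m(p,R)$ have total mass less than $h$. By \eqref{Equ:local},
$$
\T\big(\bar B(p,11R)\setminus B(o,\rho/4)\big)\leq\delta .
$$
If $|po|>3R$, then $\bar B(p,2R)$ misses $B(o,\rho/4)$, and Lemma \ref{Lem:ball} applies.

If $|po|\leq3R$, then $\bar B(o,\rho)\subset\bar B(p,4R)$. By \eqref{Equ:small} and Lemma \ref{Lem:chain}, the sphere of radius $\rho$ about $o$ splits into $N=N(N_i,\Lambda)$ cells of diameter at most $\beta\rho$. Since $\bar B(o,8R)\subset\bar B(p,11R)$, we can apply Lemma \ref{Lem:annulus}(1) with $4R$ in place of $R$. It covers $\bar B(o,4R)\setminus B(o,2\rho)$ by $16N$ sets of diameter at most $R/2$. The ball $B(o,2\rho)$ also has diameter at most $R/2$, and $\bar B(p,R)\subset\bar B(o,4R)$. So $D(p,R)\leq16N+1$, which completes the induction.

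\emph{Proof of (2).} By (1), there is $N=N(n,\mu)$ such that every sphere, of any radius $\rho$, splits into $N$ cells of diameter at most $\beta\rho$. It suffices to bound the length of a sequence of critical points with $|oy_{i+1}|\geq2|oy_i|$.

Consider a block of $2^N+1$ consecutive terms, whose distances from $o$ run from $u$ to $R$. Lemma \ref{Lem:annulus}(2) with $\rho=u/2$ shows that
$$
\T\big(\bar B(o,2R)\setminus B(o,u/8)\big)>\delta.
$$
By \eqref{Equ:local}, the balls with $s_j(o)\in(u/8,2\Lambda R]$ have total mass more than $h$. If consecutive blocks are separated by at least $\log_2(16\Lambda)$ terms, then these intervals are disjoint. So there are at most $\mu/h$ such blocks, and the length of the sequence is bounded in terms of $n$ and $\mu$.
\end{proof}

\subsection{Finiteness of the topology}

\begin{proof}[Proof of parts (1) and (2) of the Main Theorem]
By Theorem \ref{Thm:scales}(2), the critical values of each distance function are bounded. So Lemma \ref{Lem:isotopy} gives part (1). It also gives $\sum_ib_i(M)=\cont(p,r)$ for large $r$. It remains to bound $\cont$. We do this by Gromov's induction, which we include for completeness.

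Let $c(x,r)$ be the number of integers $l$ such that $2^l\geq r$ and $d(x,\cdot)$ has a critical value in $[2^l,2^{l+1})$. Then $c\leq N=N(n,\mu)$. Define the rank of the pair $(p,r)$ to be the minimum of $c(x,4r)$ over $x\in B(p,3r)$. Let $\Gamma_k$ be the supremum of $\cont(p,r)$ over pairs of rank at least $k$, with $\Gamma_k=0$ if there are none. Thus $\Gamma_{N+1}=0$.

Let $(p,r)$ have rank at least $k$. Suppose that for some $x\in B(p,3r/2)$ the function $d(x,\cdot)$ has no critical value in $[r/2,3r]$. We have $B(p,r)\subset B(x,3r)\subset B(p,5r)$, and $B(x,r/2)\to B(x,3r)$ is a homotopy equivalence. Hence $\cont(p,r)\leq\cont(x,r/2)$. The pair $(x,r/2)$ also has rank at least $k$, because $B(x,3r/2)\subset B(p,3r)$.

We replace $(p,r)$ by $(x,r/2)$ and repeat. If this never stops, then the centers stay in a compact set and the radii tend to $0$. In that case $\cont(p,r)\leq1$.

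Otherwise we may assume that $d(x,\cdot)$ has a critical value in $[r/2,3r]$ for every $x\in B(p,3r/2)$. This value lies in an interval $[2^l,2^{l+1})$ with $r/4<2^l<4r$. So $c(x,4t)\geq c(x,4r)+1$ for $t\leq r/100$. Consequently every pair $(q,t)$ with $q\in B(p,r)$ and $t\leq r/100$ has rank at least $k+1$. By Theorem \ref{Thm:scales}(1) and Lemma \ref{Lem:covering}, $\cont(p,r)\leq C(n,\mu)\Gamma_{k+1}$.

We have shown that $\Gamma_k\leq\max\{1,C(n,\mu)\Gamma_{k+1}\}$. Downward induction on $k$ bounds $\Gamma_0$.
\end{proof}

We close this section with two examples concerning the choice of hypothesis.

First, no Lebesgue norm of $K^-$ can replace $\T$ when $n\geq3$. Let $S$ be an infinite cyclic cover of a closed surface of genus two. Let $t:S\to\R$ be a smooth function that increases by $1$ under the generator of the deck group. On $S\times T^{n-2}$ consider the metric
$$
g_S+e^{-2\sqrt{1+t^2}}\,g_{T^{n-2}},
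$$
where $g_{T^{n-2}}$ is flat. It is complete, with bounded curvature and finite volume. So $K^-$ lies in every $L^q$, but $b_1$ is infinite.

Second, the exponent $2$ in Definition \ref{Def:T} cannot be changed. Fix a metric on $\R^n\#T^n$ that is Euclidean outside a compact set. Insert copies of this compact set, scaled by factors $r_i$, into disjoint balls of $\R^n$ that tend to infinity. The result is complete and has infinite topological type. If $r_j^2$ is replaced by $r_j^s$ in Definition \ref{Def:T}, then the infimum is at most $C\sum r_i^{s-2}$. This is finite for $r_i=2^{-i}$ when $s>2$, and for $r_i=2^i$ when $s<2$.

\section{Volume growth and finite point compactification}\label{Sec:volume}

In this section we prove the volume estimate and draw the conformal consequences.

\subsection{Euclidean volume growth}

We integrate the Riccati inequality against a power of the mean curvature of distance spheres, as in \cite{Gal88, PW97, Car20}. At the critical exponent this gives only a weak $L^n$ estimate, which is enough here.

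\begin{proof}[Proof of Theorem \ref{Thm:volume}]
Fix a ball $B(x,r)$. In polar coordinates $(t,\xi)$ at $x$, write the volume form as $\phi^{n-1}dt\,d\xi$ for $t<t(\xi)$, where $t(\xi)$ is the minimum of $r$ and the cut distance. Put $H=\phi_t/\phi$. Since $Ric\geq-(n-1)K^-$, we have $H_t+H^2\leq K^-$. So for $\lambda\geq0$,
\begin{equation}\label{Equ:riccati}
\partial_t\big(\phi^{n-1}(H-\lambda)_+^{n-1}\big)\leq(n-1)\phi^{n-1}(H-\lambda)_+^{n-2}(K^--\lambda H).
\end{equation}
For $n=2$, the power $(H-\lambda)_+^0$ means the indicator of $\{H>\lambda\}$. The quantity being differentiated tends to $1$ as $t\to0$. Define
$$
P(\xi)=1+(n-1)\int_0^{t(\xi)}K^-H_+^{n-2}\phi^{n-1}dt,\qquad S=\int P\,d\xi<\infty .
$$

With $\lambda=0$, \eqref{Equ:riccati} gives $(\phi_t)_+^{n-1}\leq P(\xi)$. Therefore
\begin{equation}\label{Equ:volS}
\Vol B(x,r)\leq Sr^n .
\end{equation}
With $\lambda>0$ it gives $\int_{B(x,r)}\lambda H(H-\lambda)_+^{n-2}dvol\leq S$, and so $\Vol\{H>2\lambda\}\leq S\lambda^{-n}$. Integrating over the levels, we obtain for measurable $X\subset B(x,r)$
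$$
\int_XH_+^{n-2}dvol\leq C(n)S^{1-2/n}\Vol(X)^{2/n}.
$$
Now let $K^-\leq\sum a_j1_{B_j}$, where $B_j=B(x_j,r_j)$ and $\sum a_jr_j^2<\infty$. Put $Z=\sum_ja_j\Vol(B_j\cap B(x,r))^{2/n}$. Then $S\leq C(n)(1+S^{1-2/n}Z)$, and hence
\begin{equation}\label{Equ:SZ}
S\leq C(n)(1+Z^{n/2}).
\end{equation}

Fix $o\in M$ and $R>0$. Let $\Theta$ be the supremum of $r^{-n}\Vol B(x,r)$ over all balls with $|ox|+2r\leq R$. It is finite by Bishop's inequality on $\bar B(o,R)$. For such a ball we claim that
$$
\Vol(B_j\cap B(x,r))\leq\Theta(4r_j)^n.
$$
This is clear if $r_j\geq r/4$. If $r_j<r/4$ and $x'$ is a point of the intersection, then the intersection lies in $B(x',2r_j)$, and $|ox'|+4r_j\leq R$. This proves the claim.

For any $J$ we conclude that
$$
Z\leq Z_J+16\,\Theta^{2/n}\sum_{j>J}a_jr_j^2,\qquad Z_J=\sum_{j\leq J}a_j\Vol(B_j)^{2/n}.
$$
Choose $J$, independently of $R$, so that the tail sum is small in terms of $n$. Then \eqref{Equ:volS} and \eqref{Equ:SZ} give $\Theta\leq C(n)(1+Z_J^{n/2})+\Theta/2$. This bounds $\Theta$ independently of $R$.
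\end{proof}

By Theorem \ref{Thm:volume} and Minkowski's inequality,
\begin{equation}\label{Equ:Ln2}
\|K^-\|_{L^{n/2}(M)}\leq\sum_ja_j\Vol(B_j)^{2/n}\leq C\sum_ja_jr_j^2<\infty .
\end{equation}
So the finiteness of $\T(M)$ implies $K^-\in L^{n/2}$. The two conditions are equivalent when $n=2$.

\subsection{Parabolicity and compactification}

Recall that $M$ is $n$-parabolic if, for every compact set, there are compactly supported functions $u$ equal to $1$ on that set with $\int|\nabla u|^n$ arbitrarily small. This property is conformally invariant.

\begin{proof}[Proof of part (3) of the Main Theorem]
For large $R$, let $u$ be the function $2-\log d(o,\cdot)/\log R$ truncated to $[0,1]$. It equals $1$ on $B(o,R)$ and vanishes outside $B(o,R^2)$. Summing Theorem \ref{Thm:volume} over dyadic annuli gives $\int|\nabla u|^n\leq C(\log R)^{1-n}$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:L1}]
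Let $\{x_j\}$ be a maximal set of points with mutual distances at least $2$. The balls $B(x_j,2)$ cover $M$, and the balls $B(x_j,1)$ are disjoint. The number $a_j=\sup_{B(x_j,2)}K^-$ is at most $\sup_{B(x,3)}K^-$ for every $x\in B(x_j,1)$. Hence $\T(M)\leq4\sum a_j\leq4I/v$, and the Main Theorem applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:conformal}]
For (1), let $X$ be the complement of $M$ in the closed manifold. Since $M$ is $n$-parabolic, the functions $1-u$ show that $X$ has zero $n$-capacity. So $X$ has Hausdorff dimension $0$ (see \cite[Lemma 2.1]{MQ20}).

Given $m$ distinct points of $X$, we can therefore surround them by disjoint small balls whose boundary spheres miss $X$. These spheres form a compact hypersurface in $M$. Each ball contains a component of its complement that is not relatively compact in $M$. So $M$ has at least $m$ ends. By part (1) of the Main Theorem, $M$ has finitely many ends. Hence $X$ is finite.

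For (2), we use \cite[Theorem 1.3]{MQ20}: a conformal immersion of a complete noncompact $n$-parabolic manifold into $\mathbb{S}^n$, $n\geq3$, is injective. Thus $M$ is conformally a domain in $\mathbb{S}^n$, and (1) applies.
\end{proof}

\begin{thebibliography}{PSW97}

\bibitem[Ab85]{Ab85} U. Abresch, \emph{Lower curvature bounds, Toponogov's theorem, and bounded topology}, Ann. Sci. \'Ecole Norm. Sup. (4) 18 (1985), 651--670.

\bibitem[Ab87]{Ab87} U. Abresch, \emph{Lower curvature bounds, Toponogov's theorem, and bounded topology II}, Ann. Sci. \'Ecole Norm. Sup. (4) 20 (1987), 475--502.

\bibitem[AKP11]{AKP11} S. Alexander, V. Kapovitch and A. Petrunin, \emph{Alexandrov meets Kirszbraun}, arXiv:1012.5636.

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Car20]{Car20} G. Carron, \emph{Euclidean volume growth for complete Riemannian manifolds}, Milan J. Math. 88 (2020), 455--478.

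\bibitem[CH02]{CH02} G. Carron and M. Herzlich, \emph{The Huber theorem for non-compact conformally flat manifolds}, Comment. Math. Helv. 77 (2002), 192--220.

\bibitem[CQY00]{CQY00} S.-Y. A. Chang, J. Qing and P. Yang, \emph{Compactification of a class of conformally flat 4-manifold}, Invent. Math. 142 (2000), 65--93.

\bibitem[Ch91]{Ch91} J. Cheeger, \emph{Critical points of distance functions and applications to geometry}, Lecture Notes in Math. 1504, Springer, 1991, 1--38.

\bibitem[CL22]{CL22} B. Chen and Y. Li, \emph{Huber's theorem for manifolds with $L^{n/2}$ integrable Ricci curvatures}, preprint.

\bibitem[CV35]{CV35} S. Cohn-Vossen, \emph{K\"urzeste Wege und Totalkr\"ummung auf Fl\"achen}, Compositio Math. 2 (1935), 69--133.

\bibitem[DK25]{DK25} X. Dai and G. Knieper, \emph{Maximal stretch and Lipschitz maps on Riemannian manifolds of negative curvature}, arXiv:2507.02617.

\bibitem[Gal88]{Gal88} S. Gallot, \emph{Isoperimetric inequalities based on integral norms of Ricci curvature}, Ast\'erisque 157--158 (1988), 191--216.

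\bibitem[Gr81]{Gr81} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem[GS77]{GS77} K. Grove and K. Shiohama, \emph{A generalized sphere theorem}, Ann. of Math. 106 (1977), 201--211.

\bibitem[GK17]{GK17} F. Gu\'eritaud and F. Kassel, \emph{Maximally stretched laminations on geometrically finite hyperbolic manifolds}, Geom. Topol. 21 (2017), 693--840.

\bibitem[Hu57]{Hu57} A. Huber, \emph{On subharmonic functions and differential geometry in the large}, Comment. Math. Helv. 32 (1957), 13--72.

\bibitem[KS19]{KS19} K. Kondo and Y. Shinoda, \emph{On sufficient conditions to extend Huber's finite connectivity theorem to higher dimensions}, arXiv:1912.11255.

\bibitem[KT10]{KT10} K. Kondo and M. Tanaka, \emph{Total curvatures of model surfaces control topology of complete open manifolds with radial curvature bounded below II}, arXiv:0901.4019.

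\bibitem[LS97]{LS97} U. Lang and V. Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. 7 (1997), 535--560.

\bibitem[MQ20]{MQ20} S. Ma and J. Qing, \emph{On Huber's type theorems in general dimensions}, arXiv:2012.01621.

\bibitem[PSW97]{PSW97} P. Petersen, S. Shteingold and G. Wei, \emph{Comparison geometry with integral curvature bounds}, Geom. Funct. Anal. 7 (1997), 1011--1030.

\bibitem[PW97]{PW97} P. Petersen and G. Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. 7 (1997), 1031--1045.

\bibitem[SY89]{SY89} J.-P. Sha and D.-G. Yang, \emph{Examples of manifolds of positive Ricci curvature}, J. Differential Geom. 29 (1989), 95--103.

\bibitem[Th86]{Th86} W. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, preprint (1986), arXiv:math/9801039.

\end{thebibliography}

\end{document}
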